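\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\cmc}{\textsc{cmc}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\zb}{{\bar z}}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\tJ}{\widetilde J}

\title[The Morse index of \cmc\ tori]{The Morse index of constant mean curvature tori,\\ and tori with bubbletons}
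\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Morse index of a constant mean curvature torus in $\bbR^3$, $\bbS^3$ or $\bbH^3$ from its spectral data, in closed form whenever the spectral curve is nonsingular. We show that the index twisted by a flat line bundle has mean value exactly the Willmore energy divided by $\pi$. We conclude by constructing tori with bubbletons in $\bbS^3$ and $\bbH^3$, which answers a question of Bobenko in these two space forms.
\end{abstract}

\maketitle

\section*{Introduction}

A constant mean curvature (\cmc) torus in a three-dimensional space form is encoded by a hyperelliptic curve, its spectral curve \cite{PS,Hit,Bob}. Kilian, Schmidt and Schmitt \cite{KSS} deform this curve in order to flow through the tori in $\bbS^3$. In the equivariant case they obtain a graph that branches at double points on the unit circle, and they end with an instability result. This picture suggests two questions. How does the spectral curve determine the Morse index? And can there be double points off the unit circle? We treat the first question in all three space forms, and answer the second in $\bbS^3$ and $\bbH^3$.

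As far as we know, exact values of the index have been available only for tori with a continuous symmetry, see \cite{RS,MP}. Even for the Wente tori there are only bounds and numerical estimates \cite{Ro1,LSR}. In general one has lower bounds in terms of the spectral genus \cite{Ro2}, and estimates by the area with non-sharp constants \cite{EM,GNY}.

Our formula uses the half $\Sigma^+$ of the spectral curve which lies over the punctured unit disc. Each of its points carries a Floquet multiplier $\mu$, and $\mu^2$ defines a holomorphic line bundle on the torus. This gives a holomorphic map $q$ from $\Sigma^+$ to the Jacobian of the torus. We show that the index of the Jacobi operator, twisted by a generic flat unitary line bundle, is the number of preimages of that bundle under $q$ (Theorem~\ref{th:twisted}). It follows that the mean twisted index is $\calW/\pi$, where $\calW$ is the Willmore energy. Thus Weyl's law holds on average without any error term. The Morse index itself belongs to the trivial bundle, which is the most degenerate one. For every torus with nonsingular spectral curve, of any spectral genus, we prove in Theorem~\ref{th:index} that
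\[
 \ind = Z+n+\varepsilon\,.
\]
Here $Z$ counts preimages of the trivial bundle, $n$ is the number of zeros in the unit disc of an explicit rational function, and $\varepsilon\in\{0,1\}$ is read off from a sum of residues. In $\bbR^3$ always $\varepsilon=1$. A similar formula gives the index for volume preserving variations.

The proof rests on one identity. Pinkall and Sterling \cite{PS} use a recursion to produce Jacobi fields from Jacobi fields. We extend it to arbitrary functions, and find that it decreases the second variation by a sum of three squares (Lemma~\ref{le:stein}). As in the inertia theorems for the Stein equation in matrix theory \cite{St,Wi}, the index is then the number of eigenvalues of the recursion outside the unit circle. These eigenvalues are located by the family of holomorphic structures studied by Hitchin \cite{Hit}. The rational function counted by $n$ is, up to a M\"obius transformation, the one whose winding number appears in \cite{CS}.

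A double point off the unit circle allows a Bianchi-B\"acklund transform, which adds a bubbleton \cite{SW} and makes the spectral curve singular. Whether this can happen on a torus was asked by Bobenko \cite{Bob}. The question is recorded as open in \cite{KSS}, where the equivariant case is excluded. Recent work on nodal spectral curves \cite{Og} concerns nodes on the unit circle. We prove that tori with bubbletons exist in $\bbS^3$ for every geometric genus $g\ge2$ and in $\bbH^3$ for every $g\geq4$, with a dense set of mean curvatures (Theorem~\ref{th:bubbleton}). We use curves with an additional involution, as in \cite{EKT}, and the Wronskian of the Whitham deformation from \cite{GS,KSS}. For tori in $\bbR^3$ and for minimal tori in $\bbS^3$ our construction has one more equation than unknowns, and we do not settle these two cases.

\section{Spectral curve}\label{sec:curve}

Let $T=\bbC/\Gamma$ be conformally immersed with constant mean curvature $H$ in the space form of curvature $K\in\{0,1,-1\}$. Then $H^2+K>0$. We choose the coordinate $z$ so that the metric is $4(H^2+K)^{-1}e^{2\omega}|dz|^2$ and the principal curvatures are $H\pm\sqrt{H^2+K}\,e^{-2\omega}$. We write $E=e^{2\omega}$, and $\av{\,\cdot\,}$ for the mean value over the flat torus $T$, whose area is $|T|$. The Gauss equation reads
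\begin{equation}\label{eq:gauss}
 \omega_{z\zb}+E-E^{-1}=0\,.
\end{equation}
Hence $m:=\av{E}=\av{E^{-1}}$, and the Willmore energy is $\calW=\int(H^2+K)\,dA=4m|T|$. Equation \eqref{eq:gauss} says that $d+\alpha$ is flat for all $\lambda\in\bbC^\times$, where $\alpha=\alpha'dz+\alpha''d\zb$ and
\begin{equation}\label{eq:lax}
 \alpha'=\begin{pmatrix}\frac12\omega_z&\lambda^{-1}e^{\omega}\\ e^{-\omega}&-\frac12\omega_z\end{pmatrix},\qquad
 \alpha''=\begin{pmatrix}-\frac12\omega_\zb&-e^{-\omega}\\ -\lambda e^{\omega}&\frac12\omega_\zb\end{pmatrix}.
\end{equation}
These connections are unitary for $|\lambda|=1$. Until Section~\ref{sec:bubbletons} a dot denotes $\partial/\partial\lambda$. We use the following three facts from \cite{PS,Hit,Bob}; see also \cite[Section 1]{KSS}.

\smallskip
(F1) There is a $\Gamma$-periodic solution of $dX+[\alpha,X]=0$ without zeros for $\lambda\in\bbC^\times$, of the form
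\[
 X=\begin{pmatrix}\mathsf U&-e^{\omega}\mathsf P\\ \lambda e^{-\omega}\mathsf R&-\mathsf U\end{pmatrix}.
\]
Here $\mathsf U,\mathsf P,\mathsf R$ are polynomials in $\lambda$ of degree at most $g$, with values $0,1,-1$ at $\lambda=0$. Their top coefficients satisfy $E\mathsf P_g=-E^{-1}\mathsf R_g=b_g$ with a constant $b_g\ne0$. Then $-\det X=\lambda a(\lambda)$ with a polynomial $a$ of degree $2g$ and $a(0)=1$, whose roots are symmetric under $\lambda\mapsto1/\bar\lambda$.

The \emph{spectral curve} is $\nu^2=\lambda a(\lambda)$. It is \emph{nonsingular} if $a$ has simple roots. Let $\Sigma$ be its normalization, and $\Sigma^+$ the part over $0<|\lambda|<1$. At $y=(\lambda,\nu)$, translation by $\gamma\in\Gamma$ multiplies the parallel sections $\psi$ with $X\psi=-\nu\psi$ by a number $\mu_\gamma(y)$. A \emph{double point} is a point with $\nu\neq0$ and $\mu^2=1$. There all monodromies are $\pm1$.

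\smallskip
(F2) Conversely, let $a$ have simple roots, with $\lambda^{-g}a>0$ on the unit circle. Let $\rho$ be the antiholomorphic involution of $\Sigma$ fixing the points over the circle. Suppose $\mu_1,\mu_2$ are holomorphic and nonzero over $\bbC^\times$, are inverted by $\nu\mapsto-\nu$, and satisfy $\mu_j\circ\rho=1/\bar\mu_j$. Suppose the $d\ln\mu_j$ have double poles without residues over $0$ and $\infty$, with principal parts independent over $\bbR$. Then $\Sigma$ is the spectral curve of a doubly periodic solution of \eqref{eq:gauss}, and $\pm\mu_j$ are the multipliers of two independent periods.

\smallskip
(F3) If a doubly periodic solution has trivial monodromy at two points $\lambda_1\ne\lambda_2$ of the unit circle, it defines a torus in $\bbS^3$ with $H=i(\lambda_2+\lambda_1)/(\lambda_2-\lambda_1)$. If it has trivial monodromy at a point with $0<|\lambda_1|<1$, it defines a torus in $\bbH^3$ with $H=(1+|\lambda_1|^2)/(1-|\lambda_1|^2)$. These are the \emph{sym points}. For a torus in $\bbR^3$ the differentials $d\ln\mu_\gamma$ have a common zero on the unit circle.

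\smallskip
We define multivalued holomorphic functions $p,q$ by
\[
 \mu_\gamma^2=\exp(p\gamma+q\bar\gamma)\,.
\]
They are determined up to $(p,q)\mapsto(p-\bar\kappa,q+\kappa)$, with $\kappa$ in the lattice
\[
 \Lambda=\{\kappa\in\bbC\mid \kappa\bar\gamma-\bar\kappa\gamma\in2\pi i\bbZ\ \text{ for all }\gamma\in\Gamma\}
\]
of covolume $\pi^2/|T|$. Thus $q$ maps to the Jacobian $\bbC/\Lambda$ of $T$. The function $h=p+\bar q$ is single valued. It vanishes exactly where $\mu$ is unitary, in particular over the unit circle.

\begin{lemma}\label{le:normal}
Let $\lambda_0\in\bbC^\times$ be at most a simple root of $a$. Near $\lambda_0$ there is a gauge transformation $G$, holomorphic in $\lambda$ and periodic up to sign, which takes $X$ to $X_0=X|_{z=0}$ and $\alpha$ to
\[
 (p_0\,dz+q_0\,d\zb)\,X_0\,,\qquad (p,q)=2\nu\,(p_0,q_0)\,,
\]
with $p_0,q_0$ holomorphic in $\lambda$. Moreover, with the polynomials $b=\av{E\mathsf P}$ and $c=-\av{\mathsf R}$,
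\begin{equation}\label{eq:bc}
 dp=\frac{c\,d\lambda}{\lambda\nu}\,,\qquad dq=\frac{b\,d\lambda}{\nu}\,,\qquad b(0)=m\,,\quad c(0)=1\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $d\Psi=-\alpha\Psi$ and $\Psi(0)=1$. The monodromies $\Psi(\gamma)$ commute with $X_0\neq0$. They are diagonalizable if $a(\lambda_0)\ne0$, and $\pm$ unipotent at $\lambda_0$ otherwise. In both cases logarithms for two generators give $\Psi(\gamma)=\pm\exp(-(p_0\gamma+q_0\bar\gamma)X_0)$. Put $G=\Psi\exp((p_0z+q_0\zb)X_0)$.

The form $G^{-1}\dot\alpha\,G$ differs from the derivative of the normal form by the covariant derivative of $G^{-1}\dot G$. As $X$ is parallel, this term does not affect the mean of the trace against $X$. So $\av{\tr X\dot\alpha'}=\nu\dot p$ and $\av{\tr X\dot\alpha''}=\nu\dot q$. By \eqref{eq:lax} these means are $c/\lambda$ and $b$.
\end{proof}

\section{The recursion operator}

\subsection{The index form.}
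The second variation of area in the normal direction $u$ is $4|T|$ times
\[
 Q(u)=\av{|u_\zb|^2-2(E+E^{-1})|u|^2}\,.
\]
The \emph{Morse index} $\ind$ is the index of $Q$ on $H^1(T)$. The index $\ind_{\rm vol}$ for volume preserving variations is that of its restriction to $\av{Eu}=0$. For $\kappa\notin\Lambda$ let $\calH$ be the space of $H^1_{\rm loc}$ functions with $u(z+\gamma)=e^{\kappa\bar\gamma-\bar\kappa\gamma}u(z)$. The \emph{twisted index} $\ind_\kappa$ is the index of $Q$ on this space.

We treat the twisted and the periodic case together. For $\kappa\notin\Lambda$ put $u_\pm=u$. For $\kappa=0$ put $\calH=H^1(T)/\bbC$ and $u_\pm=u-\av{E^{\pm1}u}/m$. In both cases let
\[
 \tQ(u)=\av{|u_\zb|^2-2E|u_+|^2-2E^{-1}|u_-|^2}\,,\qquad \tJ u=-u_{z\zb}-2Eu_+-2E^{-1}u_-\,.
\]
The kernel $\calN$ of $\tJ$ is the null space of $\tQ$, and has finite dimension. For $\kappa=0$ it contains $\omega_z$.

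We say that $(P,R)$ \emph{links} $u\in\calH$ to $v\in\calH$ if $P,R$ have the same multiplier as $u$ and
\begin{equation}\label{eq:link}
 P_\zb=2E^{-1}u_-\,,\qquad R_\zb=2Eu_+\,,\qquad v_\zb=EP+E^{-1}R\,.
\end{equation}
For $\kappa\notin\Lambda$ the operator $\partial_\zb$ is invertible, so $u$ determines $P,R,v$. For $\kappa=0$ the first two equations are solvable, and the constants in $P,R$ can be chosen to make the third solvable. The remaining freedom is to add a multiple of $(P,R,v)=(1,-1,-\omega_z)$, and we fix it by $\av{P-R}=0$. In both cases $Su=v$ defines an operator on $\calH$, which is compact since it gains two derivatives.

To a link we attach the three \emph{defects}
\begin{equation}\label{eq:defects}
 O_0=u_z+P+R\,,\quad O_1=P_z+2\omega_zP+2v_+\,,\quad O_2=R_z-2\omega_zR+2v_-\,.
\end{equation}

\begin{lemma}\label{le:stein}
Every link satisfies
\begin{equation}\label{eq:stein}
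 \tQ(u)-\tQ(v)=\av{|O_0|^2+\tfrac12E|O_1|^2+\tfrac12E^{-1}|O_2|^2}\,.
\end{equation}
All defects vanish if and only if $u\in\calN$, and then $v\in\calN$.
\end{lemma}
\begin{proof}
Two integrations by parts and \eqref{eq:gauss} give
\[
 \av{E|P_z+2\omega_zP|^2}=\av{E|P_\zb|^2-2\omega_{z\zb}E|P|^2}=\av{4E^{-1}|u_-|^2+2(E^2-1)|P|^2}\,.
\]
The same holds for $R$ with $\omega$ replaced by $-\omega$. Integrating the mixed terms by parts as well, and using $\av{|u_z|^2}=\av{|u_\zb|^2}$, we obtain
\begin{align*}
 \av{|O_0|^2}&=\av{|u_\zb|^2-4E|u_+|^2-4E^{-1}|u_-|^2+|P+R|^2}\,,\\
 \tfrac12\av{E|O_1|^2}&=\av{2E^{-1}|u_-|^2+(E^2-1)|P|^2-2\Real(EP\,\overline{v_\zb})+2E|v_+|^2}\,,\\
 \tfrac12\av{E^{-1}|O_2|^2}&=\av{2E|u_+|^2+(E^{-2}-1)|R|^2-2\Real(E^{-1}R\,\overline{v_\zb})+2E^{-1}|v_-|^2}\,.
\end{align*}
In the sum, the terms quadratic in $P,R$ add up to $|EP+E^{-1}R|^2=|v_\zb|^2$, and the two real parts to $-2|v_\zb|^2$. This proves \eqref{eq:stein}.

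Differentiating \eqref{eq:defects}, and using \eqref{eq:link} and \eqref{eq:gauss}, gives
\[
 (O_0)_\zb=-\tJ u\,,\quad (O_1)_\zb=2E^{-1}O_0\,,\quad (O_2)_\zb=2EO_0\,,\quad EO_1+E^{-1}O_2=-\tJ v\,.
\]
So if the defects vanish, then $u,v\in\calN$. Conversely let $u\in\calN$. For $\kappa\notin\Lambda$ the first three equations show in turn that the defects vanish. For $\kappa=0$ the defect $O_0$ is constant, and it is zero by the mean of the second equation. Then $O_1,O_2$ are constant, and they vanish because $\av{EO_1}=\av{E^{-1}O_2}=0$.
\end{proof}

Thus $S$ acts on $\calH/\calN$. Let $d(\lambda)$ be the algebraic multiplicity of $1/\lambda$ as an eigenvalue of $S$ on this quotient.

\begin{proposition}\label{pr:inertia}
The index of $\tQ$ is $\sum_{0<|\lambda|<1}d(\lambda)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{le:stein}, $\tQ(Su)<\tQ(u)$ for all $u\neq0$ in $\calH/\calN$. So $S$ has no unimodular eigenvalue there. As $S$ is compact, $\calH/\calN$ is the direct sum of an invariant subspace on which $S^j\to0$ and a finite dimensional one on which $S^{-j}\to0$. On the first $\tQ(u)\geq\lim\tQ(S^ju)=0$. On the second $\tQ(u)<\lim\tQ(S^{-j}u)=0$ for $u\ne0$. Hence the index is the dimension of the second.
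\end{proof}

\subsection{Multiplicities.}
Fix $\lambda_0\in\bbC^\times$, and consider pairs $(\xi,\tau)$ of meromorphic germs at $\lambda_0$. The germ $\xi$ takes values in the smooth trace free matrix functions of $z$ with multiplier $e^{\kappa\bar\gamma-\bar\kappa\gamma}$. The germ $\tau$ is a scalar independent of $z$, and $\tau=0$ if $\kappa\notin\Lambda$. Write
\[
 d\xi+[\alpha,\xi]+\tau\dot\alpha=D'dz+D''d\zb\,.
\]

\begin{lemma}\label{le:poles}
Let $(\xi,\tau)$ range over the pairs for which $D''$ is holomorphic at $\lambda_0$. Then the principal parts of $D'$ form a space of dimension $d(\lambda_0)$.
\end{lemma}
\begin{proof}
Write
\[
 \xi=\begin{pmatrix}u-t&-e^\omega P\\ \lambda e^{-\omega}R&t-u\end{pmatrix},\qquad\tau=4\lambda t\,.
\]
By \eqref{eq:lax}, $D''$ is holomorphic if and only if the three germs
\begin{equation}\label{eq:tails}
 P_\zb-2E^{-1}(u-t)\,,\qquad R_\zb-2E(u+t)\,,\qquad \lambda^{-1}u_\zb-EP-E^{-1}R
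\end{equation}
are. For $j\ge0$ let $u_j,P_j,R_j,t_j$ be the residues at $\lambda_0$ of $\lambda^{-j}u,\dots,\lambda^{-j}t$. For $\kappa=0$ the means of the first two germs show that $u_j\pm t_j=(u_j)_\pm$. Hence in both cases $(P_j,R_j)$ links $u_j$ to $u_{j+1}$. Since $(\lambda^{-1}-\lambda_0^{-1})^Nu$ is holomorphic for large $N$, the class $[u_0]\in\calH/\calN$ lies in the generalized eigenspace of $1/\lambda_0$.

The entries $11$, $12$, $21$ of $D'$ are $O_0$, $-e^\omega O_1$, $\lambda e^{-\omega}O_2$, where $v_\pm$ in \eqref{eq:defects} is replaced by $\lambda^{-1}(u\pm t)$. So the residues of $\lambda^{-j}O_k$ are the defects of the $j$-th link. By Lemma~\ref{le:stein} the principal part of $D'$ vanishes if and only if $[u_0]=0$.

It remains to see that every class in the generalized eigenspace occurs. Lift it to $u_0$ in the generalized eigenspace of $S$ on $\calH$. This space consists of smooth functions, and $S$ is invertible on it. Put $u=(\lambda-S^{-1})^{-1}u_0$, and let $(P,R)$ link $u$ to $Su$. For $\kappa=0$ represent $u$ with $\av{(E+E^{-1})u}=0$ and put $t=\av{E^{-1}u}/m$. Then $u$ has residue $u_0$, and the germs \eqref{eq:tails} are holomorphic because $\lambda^{-1}u-Su=-\lambda^{-1}Su_0$.
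\end{proof}

If $q(y)\in\kappa+\Lambda$, we choose the branch of $(p,q)$ with $q(y)=\kappa$ and set
\[
 z_\kappa(y)=\max\{0,\ \ord_y(q-\kappa)-\ord_y(p+\bar\kappa)\}\,.
\]
At all other points $z_\kappa(y)=0$. We define
\[
 Z(\kappa)=\sum_{y\in\Sigma^+}z_\kappa(y)\,.
\]
So $Z(\kappa)$ counts the preimages of $\kappa$ under $q$, with a correction only at points where $\mu$ is unitary.

\begin{lemma}\label{le:local}
Let $\lambda_0$ be at most a simple root of $a$. For $\kappa\notin\Lambda$, $d(\lambda_0)$ is the sum of $z_\kappa(y)$ over the points $y$ above $\lambda_0$. For $\kappa=0$ it is this sum plus $\max\{0,\ord_{\lambda_0}(b/c)\}$.
\end{lemma}
\begin{proof}
The gauge of Lemma~\ref{le:normal} conjugates $D'$ and $D''$, provided we replace $\xi$ by $G^{-1}\xi G-\tau G^{-1}\dot G$. So we may apply Lemma~\ref{le:poles} to the normal form. Then the Fourier modes $e^{\kappa'\zb-\bar\kappa'z}$ with $\kappa'\in\kappa+\Lambda$ decouple, and $\tau$ enters only for $\kappa'=0$. A block on which $D''$ is invertible at $\lambda_0$ contributes nothing. A scalar block, on which $D'$ and $D''$ multiply by functions $f'$ and $f''$, contributes $\max\{0,\ord f''-\ord f'\}$.

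If $a(\lambda_0)\ne0$, we conjugate $X_0$ to ${\rm diag}(\nu,-\nu)$. On the entry $\xi_{21}$ we have $(f',f'')=-(p+\bar\kappa',q-\kappa')$, and on $\xi_{12}$ the same with $(p,q)$ replaced by $(-p,-q)$. These blocks give $z_\kappa$ at the two points over $\lambda_0$. On the diagonal only $\kappa'=0$ matters. There the unknown is $\tau$, and $(f',f'')=\frac12(\dot p,\dot q)$. By \eqref{eq:bc} this gives the additional term.

At a simple root $X_0$ is nilpotent, so only $\kappa'=0$ contributes. As $q\in\Lambda$ there, this settles the case $\kappa\notin\Lambda$. For $\kappa=0$ use $s=\nu^2$ in place of $\lambda$, also for the dot, and conjugate $X_0$ to $\left(\begin{smallmatrix}0&1\\s&0\end{smallmatrix}\right)$. In terms of $\eta_1=\xi_{21}-s\xi_{12}$ and $\eta_2=-2\xi_{11}$, we have
\[
 \begin{pmatrix}D''_{11}\\D''_{12}\\D''_{21}+sD''_{12}\end{pmatrix}
 =M_q\begin{pmatrix}\eta_1\\ \eta_2\\ \tau\end{pmatrix},\qquad
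 M_q=\begin{pmatrix}q_0&0&0\\0&q_0&\dot q_0\\0&0&\hat q\end{pmatrix},\qquad \hat q=q_0+2s\dot q_0\,.
\]
The same holds for $D'$ with $p$ in place of $q$. Note that $\ord\hat q=\ord q_0$. The nonzero entries of $M_pM_q^{-1}$ are $p_0/q_0$, $\hat p/\hat q$ and $(p_0/q_0)^{\textstyle\cdot}\,q_0/\hat q$. Let $r=\ord q_0-\ord p_0$. If $r\le0$, this matrix is holomorphic and $d(\lambda_0)=0$. If $r>0$, its inverse is holomorphic by symmetry, so $d(\lambda_0)$ is the pole order $3r$ of its determinant. This proves the claim, since $q/p=q_0/p_0$ has order $2r$ in $\nu$ and $dq/dp=\hat q/\hat p$ has order $r$ in $s$.
\end{proof}

\section{The Morse index}

\subsection{The twisted index.}

\begin{theorem}\label{th:twisted}
For every \cmc\ torus, $\ind_\kappa=Z(\kappa)$ for all but finitely many $\kappa\in\bbC/\Lambda$. If the spectral curve is nonsingular, this holds for all $\kappa\notin\Lambda$. The mean value of $\ind_\kappa$ over $\bbC/\Lambda$ is $\calW/\pi$.
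\end{theorem}
\begin{proof}
Combine Proposition~\ref{pr:inertia} with Lemma~\ref{le:local}. Only the multiple roots of $a$ remain to be considered. At such a root the monodromies still commute, so the adjoint bundle is filtered by flat line bundles with multipliers $1$ and $\mu^{\pm2}$. Hence $D''$ is injective there, and $d=0$, unless $\kappa$ is congruent to $0$ or to $\pm q$. This excludes finitely many $\kappa$.

At $\lambda=0$ the function $\nu$ is a local coordinate, and \eqref{eq:bc} gives $p=-2/\nu+O(1)$ and $dq=(2m+O(\nu))\,d\nu$. So the zeros of $h$ over the closed disc form a compact null set. Outside its image under $q$, the number $Z(\kappa)$ equals the number $N(\kappa)$ of preimages of $\kappa$ in $\Sigma^+$. Now $dq\wedge d\bar q=dq\wedge dh=-d(h\,dq)$, and $h$ vanishes over the unit circle. By Stokes' theorem
\[
 \int_{\bbC/\Lambda}N=\frac i2\int_{\Sigma^+}dq\wedge d\bar q=\frac i2\cdot2\pi i\cdot(-4m)=4\pi m\,.
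\]
Dividing by the covolume $\pi^2/|T|$ gives $\calW/\pi$.
\end{proof}

By the argument principle, $N$ changes by one across the closed curve $q(\{|\lambda|=1\})$. Since its mean is known, $N$ can be read off from this curve and $\calW$.

\begin{corollary}
Let $T_j=\bbC/\Gamma_j$ be finite covers of a \cmc\ torus, such that the length of the shortest nonzero vector of $\Gamma_j$ tends to infinity. Then $\ind(T_j)/\calW(T_j)\to1/\pi$.
\end{corollary}
\begin{proof}
The index of $T_j$ is the sum of the indices of $T$ twisted by the characters of $\Gamma/\Gamma_j$, and these equidistribute in $\bbC/\Lambda$. The function $\ind_\kappa$ is bounded, and by the last proof it is locally constant off a compact null set. So it is Riemann integrable.
\end{proof}

\subsection{The periodic index.}
Let $Z=Z(0)$, and let $n$ be the number of zeros in $|\lambda|<1$, with multiplicity, of the rational function $dq/dp=\lambda b/c$. If $b$ and $c$ have a common root we set $\theta=\infty$. Otherwise
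\begin{equation}\label{eq:theta}
 \theta=-m\sum_{b(\lambda)=0}\Res\frac{a\,d\lambda}{\lambda\,b\,c}\,.
\end{equation}
We shall see that $\theta$ is real. We write $[\,\cdot\,]$ for $1$ if the enclosed statement holds, and for $0$ otherwise.

\begin{theorem}\label{th:index}
A \cmc\ torus in $\bbR^3$, $\bbS^3$ or $\bbH^3$ with nonsingular spectral curve has
\[
 \ind=Z+n+[\,\theta>1\,]\,,\qquad \ind_{\rm vol}=Z+n-1+[\,\theta>\tfrac12\,]\,.
\]
In particular, in $\bbR^3$ we have $\ind=Z+n+1$ and $\ind_{\rm vol}=Z+n$.
\end{theorem}
\begin{proof}
By \eqref{eq:bc} the function $\lambda b/c$ has a simple zero at $\lambda=0$. So Proposition~\ref{pr:inertia} and Lemma~\ref{le:local} give $\ind\tQ=Z+n-1$.

\emph{Step 1: reduction to one number.} The functional $\ell(u)=\av{(E-E^{-1})u}$ is well defined on $\calH$. We have
\[
 \tQ(u)=Q(u)+\tfrac2m|\av{Eu}|^2+\tfrac2m|\av{E^{-1}u}|^2\,.
\]
The constants are negative for $Q$, with $Q$-orthogonal complement $\av{(E+E^{-1})u}=0$. Both this hyperplane and the hyperplane $\av{Eu}=0$ are isomorphic to $\calH$. Hence
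\begin{equation}\label{eq:rankone}
 \ind=1+\ind\bigl(\tQ-\tfrac1m|\ell|^2\bigr)\,,\qquad \ind_{\rm vol}=\ind\bigl(\tQ-\tfrac2m|\ell|^2\bigr)\,.
\end{equation}
By the Fredholm alternative there is a real function $w$ with
\begin{equation}\label{eq:w}
 \tJ w=\tfrac{2\delta}m(E-E^{-1})\,,
\end{equation}
where either $\delta=1$, or $\delta=0$ and $\ell(w)\ne0$.

Let $t>0$. If $\delta=0$, the splitting $\calH=\ker\ell\oplus\bbC w$ shows that subtracting $t|\ell|^2$ raises the index of $\tQ$ by one. If $\delta=1$, then $\ell=\tQ(\cdot,w')$ with $w'=mw/2$. For $\ell(w')\ne0$ the same splitting is orthogonal for both forms, and the index rises by one exactly when $t\,\ell(w')>1$. For $\ell(w')=0$ the substitution $u\mapsto u-\frac t2\ell(u)w'$ shows that the two forms are equivalent. In view of \eqref{eq:rankone} it remains to prove two claims: $\delta=0$ if and only if $b,c$ have a common root, and otherwise $\ell(w)=2\theta$.

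\emph{Step 2: a Wronskian.} Normalize $w$ by $\av{(E+E^{-1})w}=0$, and define $\sigma$ by $\ell(w)=2\delta-2m\sigma$. Then $\av{E(w+\sigma)}=\delta$, and \eqref{eq:w} becomes
\[
 w_{z\zb}+2E(w+\sigma)+2E^{-1}(w-\sigma)=0\,.
\]
Replace $\omega$ in \eqref{eq:lax} by $\omega+\epsilon w$, and multiply the off-diagonal entries by $e^{\epsilon\sigma}$. The last equation says that the connection stays flat to first order in $\epsilon$. So its $\epsilon$-derivative $\beta=\beta'dz+\beta''d\zb$ is closed for $d+{\rm ad}\,\alpha$. Define polynomials $\varphi_1,\varphi_2$ of degree at most $g$ by
\begin{align*}
 \varphi_1&=\av{\tr X\beta'}=\av{\mathsf Uw_z+\mathsf R(\sigma+w)-\mathsf P(\sigma-w)}\,,\\
 \lambda\varphi_2&=\av{\tr X\beta''}=\av{-\mathsf Uw_\zb+\lambda E\mathsf P(\sigma+w)-\lambda E^{-1}\mathsf R(\sigma-w)}\,.
\end{align*}
By (F1), $\varphi_1(0)=-2\sigma$, and the coefficient of $\lambda^g$ in $\varphi_2$ is $2\sigma b_g$.

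The form $\dot\alpha$ is closed as well, and directly from \eqref{eq:lax}
\begin{equation}\label{eq:pairing}
 \av{\tr(\beta'\dot\alpha''-\beta''\dot\alpha')}=-2\delta/\lambda\,.
\end{equation}
The left side depends only on the cohomology classes of $\beta$ and $\dot\alpha$. For generic $\lambda$, Fourier expansion in the normal form shows that the cohomology is spanned by $X\,dz$ and $X\,d\zb$. As $\tr X^2=2\lambda a$, the left side equals $(\varphi_1b-\varphi_2c)/(2\lambda a)$. Therefore
\begin{equation}\label{eq:wronskian}
 \varphi_1b-\varphi_2c=-4\delta a\,.
\end{equation}

\emph{Step 3: $b$ and $c$ are coprime.} Divide \eqref{eq:wronskian} by $\lambda bc$, and sum the residues at the roots of $\lambda b$. The term $\varphi_1/(\lambda c)$ gives $-2\sigma$, and the term $\varphi_2/(\lambda b)$ gives $2\sigma$. The residue of $a\,d\lambda/(\lambda bc)$ at $0$ is $1/m$. Thus $m\sigma=\delta(1-\theta)$, that is, $\ell(w)=2\delta\theta$. Hence $\delta=1$ and $\ell(w)=2\theta$.

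\emph{Step 4: $b$ and $c$ have a common root $\lambda_0$.} If $a(\lambda_0)\ne0$, then \eqref{eq:wronskian} gives $\delta=0$. Otherwise $p_0$ and $q_0$ both vanish at $\lambda_0$. In the normal form let $\beta_0$ be the constant Fourier mode of $\beta$. Since $\beta$ is closed, $[X_0,\,q_0\beta_0'-p_0\beta_0'']=0$. Differentiating at $\lambda_0$ shows that $\dot q_0\beta_0'-\dot p_0\beta_0''$ commutes with the nilpotent matrix $X_0$, so it is a multiple of $X_0$. At $\lambda_0$ the form $\dot\alpha$ is cohomologous to $(\dot p_0\,dz+\dot q_0\,d\zb)X_0$. So the left side of \eqref{eq:pairing} is a multiple of $\tr X_0^2=0$, and again $\delta=0$.

In $\bbR^3$ the polynomials $b$ and $c$ have a common root by (F3).
\end{proof}

The right hand sides depend only on the multipliers, so both indices are constant under isospectral deformations of such a torus. Suppose there is no double point in $\Sigma^+$, and $b,c$ have no common root at a branch point. Then $Z=N(0)-g$, because each of the $g$ branch points in $\Sigma^+$ is a preimage of $0$ at which $p$ also vanishes.

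\begin{example}\rm
For flat tori $q=2\nu$, $n=1$ and $\theta=0$. So the index is the number of $\kappa\in\Lambda$ with $|\kappa|<2$, as Fourier expansion confirms.

For $g=1$ we have $b=m+b_1\lambda$ and $c=1+mb_1\lambda$, with $|b_1|=1$ and $m>1$. Hence $n=1$. Since $\mathsf U=-\lambda\omega_z$, evaluation at a maximum of $|\omega|$ gives $a=1+Mb_1\lambda+b_1^2\lambda^2$ with $M=\max(E+E^{-1})>2m$. Thus $\theta=(Mm-1-m^2)/(m^2-1)>1$. So all tori of spectral genus one in \cite{KSS}, rotational or not, have the even index $Z+2$.
\end{example}

\section{Tori with bubbletons}\label{sec:bubbletons}

\subsection{Dressing.}
We recall the Bianchi-B\"acklund transform as dressing by a simple factor \cite{TU,KScS}, and include the short verification.

\begin{lemma}\label{le:dress}
Suppose a \cmc\ torus in $\bbS^3$ or $\bbH^3$ has a nonsingular spectral curve, with a double point over $\lambda_*$. Assume $0<|\lambda_*|<1$, and that $\lambda_*$ is not a sym point. Then there is a \cmc\ torus with the same $\Gamma$ and $H$, whose spectral curve is the given one with additional nodes over $\lambda_*$ and $1/\bar\lambda_*$.
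\end{lemma}
\begin{proof}
Choose a line field $L$ which is parallel at $\lambda_*$ and is not an eigenline of $X(\lambda_*)$. It is periodic, since the monodromies there are $\pm1$. Let $\Pi$ be the orthogonal projection onto $L$, and
\[
 G=k\Bigl(\frac{\lambda-\lambda_*}{1-\bar\lambda_*\lambda}\,\Pi+1-\Pi\Bigr)\,.
\]
Here $k(z)$ is the unitary matrix for which $G|_{\lambda=0}$ is upper triangular with positive diagonal. Then $G$ is periodic, it is unitary for $|\lambda|=1$, and $\det G$ does not depend on $z$.

The form $\tilde\alpha=G\alpha G^{-1}-dG\,G^{-1}$ has no pole at $\lambda_*$, because $L$ is parallel there. It has none at $1/\bar\lambda_*$, where $L^\perp$ is parallel. So $\tilde\alpha'$ is affine in $\lambda^{-1}$, and $\tilde\alpha''=-(\tilde\alpha')^*$ on the unit circle. Let $e^{\tilde\omega-\omega}$ be the ratio of the diagonal entries of $G|_{\lambda=0}$. Then the $\lambda^{-1}$ term of $\tilde\alpha'$ has the single entry $e^{\tilde\omega}$, and $\tilde\alpha''|_{\lambda=0}$ is upper triangular with diagonal $\mp\frac12\tilde\omega_\zb$. The residue of $\tr(\alpha')^2$ at $\lambda=0$ is unchanged, which fixes the remaining entry. Hence $\tilde\alpha$ is \eqref{eq:lax} for $\tilde\omega$.

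The monodromies at the sym points are only conjugated, so $\tilde\omega$ gives a torus by (F3). The field $(\lambda-\lambda_*)(1-\bar\lambda_*\lambda)\,GXG^{-1}$ is parallel and periodic. It is holomorphic and nonzero at $\lambda_*$, because $L$ is not an eigenline. Such a field is unique up to a scalar function of $\lambda$, since the monodromy is generically not scalar. So the new polynomial $a$ has a double root at $\lambda_*$, and by symmetry at $1/\bar\lambda_*$. Its other roots are unchanged.
\end{proof}

We call the result a \emph{torus with a bubbleton}. The genus $g$ of $\Sigma$ is its \emph{geometric genus}.

\subsection{Symmetric curves.}
Put $x=\frac12(\lambda+\lambda^{-1})$, so that the unit circle corresponds to $[-1,1]$. Let $A(x)$ be a real polynomial of degree $g\ge2$ with simple roots, positive on $(-\infty,1]$, and normalized by $A(0)=1$. Let $\Sigma$ be the curve $\nu^2=\lambda^{g+1}A(x)$. Put
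\[
 (A_1,A_2)=\begin{cases}\bigl((1+x)A,\ (1-x)A\bigr)&\text{for even }g,\\ \bigl((1-x^2)A,\ A\bigr)&\text{for odd }g.\end{cases}
\]
The square roots $w_j$ of $A_j$ are meromorphic on $\Sigma$. So $\Sigma$ covers the two curves $w_j^2=A_j(x)$. These are branched at $\infty$, and have genera $g_j\geq1$ with $g_1+g_2=g$.

On the $j$-th curve there is a differential $dk_j=B_j(x)\,dx/w_j$ with real periods, where $B_j$ is a real polynomial of degree $g_j$. It is unique up to a real factor, and depends analytically on $A$. We integrate it from the smallest real root of $A_j$. Then $k_1$ is real on $(-1,1)$ and imaginary on $(-\infty,-1)$, while $k_2$ is real on $(-\infty,1)$. Since $A_1A_2=(1-x^2)A^2$, at infinity $k_1$ and $k_2$ are asymptotic to real multiples of $\sqrt x$ and $\sqrt{-x}$. Thus a zero of $k_1$ in $(-\infty,-1)$ is a point off the unit circle at which both $k_j$ are real.

\begin{lemma}\label{le:zeros}
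Let $r_1,\dots,r_l<-1$ be distinct, with $2l\le g$. Then there is a polynomial $A$ as above for which $k_1$ has a simple zero arbitrarily close to each $r_i$.
\end{lemma}
\begin{proof}
Take $A$ proportional to $A^0\prod_i((x-r_i)^2+\epsilon^2)$, where $A^0$ has $g-2l$ simple roots in $(1,\infty)$. Let $k_1^0$ be the integral that belongs to $A^0$, and scale both integrals to be asymptotic to $\sqrt x$. The functions $|\Imag k_1|$ and $v^0=|\Imag k_1^0|$ are subharmonic on the $x$-plane, and their difference tends to $0$ at infinity. Both vanish on the set $I=\{x\in\bbR\mid A_1(x)\geq0\}$, which does not depend on $\epsilon$. Off $I$ a branch of $\Imag k_1^0$ is single valued and asymptotic to $|\Imag\sqrt x|$. By the maximum principle this branch is positive, so it equals $v^0$, and $|\Imag k_1|\le v^0$.

Remove from the plane the set $I$ and the segments $[r_i-i\epsilon,r_i+i\epsilon]$. On the complement let $v^\epsilon$ be the branch of $\Imag k_1$ asymptotic to $v^0$. Then $v^\epsilon-v^0$ is harmonic, vanishes on $I$ and at infinity, and is bounded on the segments uniformly in $\epsilon$. As the segments shrink to points, $v^\epsilon\to v^0$ at all other points. So for fixed small $\delta$ and small $\epsilon$, $v^\epsilon$ is positive at all $r_i\pm\delta$. Continuation of $k_1$ along the real axis switches between $v^\epsilon$ and $-v^\epsilon$ at each $r_i$. Hence $k_1$ has a zero in each interval $(r_i-\delta,r_i+\delta)$.

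The set $\bbR\setminus I$ has $g_1-l$ bounded components. The integral of $dk_1$ over each is imaginary and is half a period, so it vanishes, and $B_1$ has a root there. By Rolle's theorem, the $l$ zeros above and the zero at $-1$ give $l$ more roots. As $\deg B_1=g_1$, the $l$ zeros are simple.
\end{proof}

\subsection{The period map.}
Let $\varpi_j\in\bbR^{g_j}$ be the vector of periods of $dk_j$ over a basis of the cycles invariant under complex conjugation. Twice any period is an integer combination of its entries. Further $\varpi_j\neq0$, since $k_j$ would otherwise be a meromorphic function of degree one.

For $\bbS^3$ take $A$ from Lemma~\ref{le:zeros} with $l=1$, and let $x_*$ be the zero of $k_1$. It persists, and depends analytically on $A$. Let $x_1\in(-1,1)$ be a further parameter, and put
\[
 \Phi(A,x_1)=\bigl([\varpi_1:k_1(x_1)],\ [\varpi_2:k_2(x_1):k_2(x_*)]\bigr)\in\bbR\mathrm P^{g_1}\times\bbR\mathrm P^{g_2+1}\,.
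\]
For $\bbH^3$ take $l=2$, call the two zeros $x_1$ and $x_*$, and put
\[
 \Phi(A)=\bigl([\varpi_1],\ [\varpi_2:k_2(x_1):k_2(x_*)]\bigr)\in\bbR\mathrm P^{g_1-1}\times\bbR\mathrm P^{g_2+1}\,.
\]
In both cases $\Phi$ is an analytic map between manifolds of equal dimension, namely $g+1$ and $g$.

\begin{lemma}\label{le:rank}
The map $\Phi$ is a local diffeomorphism on a dense open set.
\end{lemma}
\begin{proof}
Otherwise the constant rank theorem gives a nonconstant analytic path of parameters, $t\mapsto(A,x_1)$, along which $\Phi$ is constant. Rescale the $k_j$ so that their periods and their values at $x_1$ and $x_*$ are constant. In this proof a dot denotes $\partial/\partial t$ at fixed $x$.

The function $\dot k_j$ is single valued and odd in $w_j$, with at most simple poles at the branch points. So $\dot k_j=D_j/w_j$ with a polynomial $D_j$ of degree at most $g_j+1$. If $e(t)$ is a root of $A$, then $\dot k_j+\dot e\,\partial_xk_j$ is bounded near $e$. If $e$ is $x_1$ or $x_*$, it vanishes at $e$. In either case $D_j(e)=-\dot e\,B_j(e)$ for $j=1,2$. Hence $D_1B_2-D_2B_1$, which has degree at most $g+1$, has $g+2$ distinct roots. So it vanishes, and
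\[
 \dot k_j=\frac{D_1}{B_1}\,\partial_xk_j\qquad\text{for } j=1,2\,.
\]
Since $D_1/B_1=O(x)$, we can integrate this equation near $x=\infty$. We get biholomorphic germs $\phi_t$ fixing $\infty$, with $\phi_0={\rm id}$, which pull back the rational quadratic differentials $dk_j^2$ at time $t$ to those at time $0$.

Consider the rational functions $F_1=dk_2^2/dk_1^2$ and $F_2=dF_1^2/dk_1^2$. The first is not constant, as it has odd order at $-1$. By L\"uroth's theorem they generate a field $\bbC(r)$ with a rational function $r(x)$. Then $dk_1^2=dF_1^2/F_2$ is a pullback under $r$. At a point of local degree $e$, a pole of order $j$ pulls back to one of order $e(j-2)+2$. But $dk_1^2$ has a pole of order three at $\infty$, and otherwise at most simple poles. So $r$ is unramified at $\infty$ and takes its value there only once. Thus $\deg r=1$.

Hence for each $t$ the map $(F_1,F_2)$ is birational onto a plane curve. This curve does not depend on $t$, because $\phi_t$ identifies the germs at $\infty$. So $\phi_t$ is birational, and thus affine. It matches the finite points at which $dk_j^2$ has odd order, which are the roots of $A_j$. The points $\pm1$ are the only roots of exactly one of $A_1,A_2$, so by continuity $\phi_t$ fixes them. Therefore $\phi_t={\rm id}$ and $A$ is constant. Then $x_1$ is constant too, as $k_2(x_1)$ is. This is a contradiction.
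\end{proof}

\begin{theorem}\label{th:bubbleton}
For every $g\ge2$ there are \cmc\ tori with a bubbleton in $\bbS^3$ of geometric genus $g$, and their mean curvatures are dense in $\bbR$. For every $g\geq4$ there are such tori in $\bbH^3$, and their mean curvatures are dense in $(1,\infty)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{le:rank}, the parameters at which both components of $\Phi$ are rational are dense. For such parameters rescale the $k_j$ so that all the homogeneous coordinates of $\Phi$ lie in $4\pi\bbZ$. Then $\mu_j=\exp(ik_j)$ is single valued, is inverted by $w_j\mapsto-w_j$, and equals $1$ over $x_1$ and $x_*$.

Pull the $\mu_j$ back to $\Sigma$. There $x\circ\rho=\bar x$ and $w_j\circ\rho=\bar w_j$, since $x$ and $w_j$ are real over the unit circle. Hence $\mu_j\circ\rho=1/\bar\mu_j$. The principal parts are independent over $\bbR$ by the asymptotics of the $k_j$. By (F2) we obtain a doubly periodic solution with spectral curve $\Sigma$. After passing to a sublattice, its monodromy is trivial at all values of $\lambda$ over $x_1$ and $x_*$.

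We take the values over $x_1$ as sym points. By (F3) this gives a torus with $|H|=|x_1|/\sqrt{|1-x_1^2|}$. It lies in $\bbS^3$ if $|x_1|<1$, and in $\bbH^3$ if $x_1<-1$. Over $x_*$ there is a double point with $\lambda_*\in(-1,0)$, and Lemma~\ref{le:dress} adds the bubbleton. Finally, $x_1$ can be taken arbitrarily close to any prescribed point of $(-1,1)$ in the first case, and of $(-\infty,-1)$ in the second.
\end{proof}

The bound $g\ge2$ in $\bbS^3$ is optimal, because by \cite{KSS} the spectral curves of tori of genus zero and one have no double points off the unit circle. The theorem also shows that the theta functions of nonsingular spectral curves do not account for all \cmc\ tori in $\bbS^3$ and $\bbH^3$.

\end{document}
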